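# Asymptotically dense escape orbits in the planar three-body problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the planar Newtonian three-body problem with masses $1,\mu m_1,\mu m_2$, on a level of negative energy and fixed angular momentum. Given any ratio $m_1/m_2$ and any $\delta>0$, we prove that for small $\mu$ a single orbit is $\delta$-dense, modulo rotations, in a prescribed compact part of the domain where the two Kepler ellipses cross. Below an explicit value of the angular momentum, this orbit can be chosen to escape in the past and in the future. For equal planets and zero angular momentum, we deduce that escape orbits are asymptotically dense in the entire level. This proves, on that level, an asymptotic form of the Birkhoff–Herman conjecture. We also obtain density at the scale $\mu^\gamma$, for every $\gamma<1/3$, in an open dense part of the crossing domain.

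## 1. Introduction and main results

This paper deals with the density of unbounded motions in the three-body problem at negative energy. Following Birkhoff [B27], Herman [H98] asked whether the nonwandering set is nowhere dense in each energy level, and called this the oldest open question in dynamical systems. We study its asymptotic form, in which density is replaced by $\delta$-density, with $\delta\to0$ as two of the masses tend to zero. We do not answer the question for fixed masses.

The closest earlier density theorem is due to Guardia, Kaloshin and Zhang [GKZ18]. It states that collision orbits of the restricted circular problem are $O(\mu^{1/20})$-dense in an open set of crossing orbits. Guardia, Lamas and Seara [GLS25] study the final motions of near-collision orbits in the same restricted problem. Our results concern the unrestricted problem. To our knowledge, asymptotic density of escape orbits was not known on any entire level of negative energy and angular momentum, nor was asymptotic transitivity known in the crossing domain.

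We identify the plane with $\mathbb C$. The Sun has mass $1$ and the planets have masses $\mu m_1,\mu m_2$, where $0<m_1\le m_2$ and $m_1+m_2=1$. Let $q_1,q_2$ be their positions relative to the Sun, let $v_k=\dot q_k$, and set
$$Q=m_1q_1+m_2q_2,\qquad x=q_1-q_2,\qquad V=\dot Q,\qquad w=\dot x .$$
With $f(q)=-q/|q|^3$, Newton's equations read
$$\ddot Q=(1+\mu)\big(m_1f(q_1)+m_2f(q_2)\big),\qquad \ddot x=f(q_1)-f(q_2)+\mu f(x).\tag{1}$$
The phase space is $\mathscr P=\{q_1,q_2,x\neq0\}\subset\mathbb R^8$. The energy and the angular momentum, divided by $\mu$, are
$$H_\mu=\frac{|V|^2}{2(1+\mu)}+\frac{m_1m_2|w|^2}{2}-\frac{m_1}{|q_1|}-\frac{m_2}{|q_2|}-\frac{\mu m_1m_2}{|x|},\qquad C_\mu=\frac{Q\wedge V}{1+\mu}+m_1m_2\,x\wedge w .$$
By scaling, it is enough to study the levels
$$M_\mu=\{H_\mu=-\tfrac12,\ C_\mu=c\}.$$

For $\mu=0$ the planets follow independent Kepler motions, and we allow $x=0$ in $M_0$. The *crossing domain* $\mathscr X\subset M_0$ is the open set where both orbits are nondegenerate ellipses which intersect transversely.

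Let $\mathscr E_\mu$ be the set of wandering points of $M_\mu$ whose solution has no collision for $t\ge0$ and sends one planet to infinity as $t\to+\infty$. A set $S$ is *$\delta$-dense* in $K$ if each point of $K$ lies within distance $\delta$ of a rotated copy of a point of $S$. Our first result covers a whole level.

**Theorem 1.1.** *Assume $m_1=m_2$ and $c=0$. For each compact set $K\subset\mathscr P$ and each $\delta>0$, there is $\mu_0>0$ such that $\mathscr E_\mu$ is $\delta$-dense in $M_\mu\cap K$ for $0<\mu<\mu_0$.*

Three-body motions with zero angular momentum are planar, so the theorem also applies in space. It will be deduced from the next one, in which the ratio of the masses is arbitrary. Set
$$c_*=\max_{0\le r\le 2m_2}\Big(m_1\sqrt{2r}+m_2\sqrt{2r-r^2/m_2}\Big).$$
For equal planets, $c_*=\sqrt{27/32}$.

**Theorem 1.2.** *Assume $|c|<1$. Let $K\subset M_0$ be a compact subset of the closure of $\mathscr X$, and let $\delta>0$. For all small enough $\mu>0$, there is a solution in $M_\mu$, defined on $\mathbb R$ and without collision, whose orbit is $\delta$-dense in $K$. If $|c|<c_*$, this orbit can be chosen in $\mathscr E_\mu$, with $|q_1(t)|\to\infty$ as $t\to\pm\infty$.*

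We also give a rate.

**Theorem 1.3.** *Assume $|c|<c_*$. There is an open dense subset $\mathscr X'$ of $\mathscr X$ such that, for each compact set $K\subset\mathscr X'$ and each $\gamma<1/3$, the set $\mathscr E_\mu$ is $\mu^\gamma$-dense in $K$ for all small enough $\mu>0$.*

Our orbits are solutions of the second species in the sense of Poincaré: they shadow chains of Kepler arcs joined at collisions of the planets. Such solutions were constructed for restricted problems in [MN95, BM00, Bo06]. Shadowing theorems for the unrestricted problem are due to Bolotin and Negrini [BN11] and Bolotin [Bo16]. Proposition 5.2 below is a variant of their results.

The new point is the global connectivity of the chains. For $c=0$, chains of ellipses have an additional first integral. We change its value by passing through the collinear motions, which are accessible from all its levels. Asymptotically dense projected orbits were obtained by linking chains through a common degenerate locus in [MS14], for specially designed perturbations of an integrable system.

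The plan is the following.

- In Section 2 we describe pairs of Kepler orbits in terms of their intersection points.
- In Section 3 we disregard the timing of the planets and prove that any collision site can be reached from any other one.
- In Section 4 we restore the timing and obtain dense chains of collision arcs.
- In Section 5 we shadow these chains and prove the three theorems.

## 2. Pairs of Kepler orbits

In Sections 2 to 4 we take $\mu=0$ and $|c|<1$. Planet $k$ has energy $e_k=\frac12|v_k|^2-1/|q_k|$ and angular momentum $G_k=q_k\wedge v_k$. On $M_0$,
$$m_1e_1+m_2e_2=-\tfrac12,\qquad m_1G_1+m_2G_2=c .$$

**1.** The differentials $dH_0,dC_0$ are independent on $M_0$. Otherwise their Hamiltonian vector fields would be proportional, so both planets would move on circles with the same angular velocity, which forces $|c|=1$. Thus $M_0$ is a $6$-dimensional manifold, and each point of $M_0\cap\mathscr P$ is a limit of points of $M_\mu$.

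The same comparison of vector fields shows that $e_1$ and $G_1$ are submersions on $M_0$, except possibly on the nowhere dense set where both orbits are circular.

**2.** A *collision state* is a point of $M_0$ with $x=0$ and $w\ne0$. We write it as
$$Q=re^{i\vartheta},\qquad V=(U+ic/r)e^{i\vartheta},\qquad w=|w|e^{i(\vartheta+\varphi)},$$
where
$$m_1m_2|w|^2=\frac2r-1-U^2-\frac{c^2}{r^2}.\tag{2}$$
Collision states form a $4$-dimensional manifold with coordinates $(Q,U,\varphi)$. Modulo rotations we denote them by $(b,\varphi)$, and we call $b=(r,U)$ the *site*. An elastic scattering of the planets changes only $\varphi$.

Setting $g=r|w|\sin\varphi$, the radial velocities and angular momenta are
$$u_1=U+m_2|w|\cos\varphi,\quad u_2=U-m_1|w|\cos\varphi,\qquad G_1=c+m_2g,\quad G_2=c-m_1g .$$
We put
$$\Gamma=G_1G_2,\qquad D=u_1G_2-u_2G_1=c|w|\cos\varphi-Ug .$$
Direct computation gives
$$D=r\,v_1\wedge v_2,\qquad \partial_\varphi e_1=m_2D/r.\tag{3}$$
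Let $\mathscr S$ be the open set of states $(b,\varphi)$ with $e_1<0$, $e_2<0$ and $\Gamma D\neq0$. Let $B$ be the set of their sites.

**Lemma 2.1.** *If $c\neq0$, then $B$ is connected. If $c=0$, then $B$ does not meet $\{U=0\}$, and it meets each line $U=\mathrm{const}\ne0$ in an open interval with upper end $r=2/(1+U^2)$.*

*Proof.* For a given site, the open sets $\{e_1<0\}$ and $\{e_2<0\}$ cover the circle of angles $\varphi$. They therefore intersect if and only if both are nonempty. The minima of $|v_1|$ and $|v_2|$ are $\big||V|-m_2|w|\big|$ and $\big||V|-m_1|w|\big|$, and $|V|^2<2/r$. Moreover, $\Gamma D$ is a nonzero trigonometric polynomial in $\varphi$ if and only if $V\ne0$. Hence
$$B=\big\{V\ne0,\ \ 0<m_2|w|<|V|+\sqrt{2/r}\big\}.$$

For $c\neq0$ we use the coordinate
$$z=\frac cr-\frac1c+iU,\qquad\text{so that}\qquad m_1m_2|w|^2=c^{-2}-1-|z|^2 .\tag{4}$$
The sites fill a disc. The set $B$ contains a collar of its boundary and is stable under increasing $|U|$ within the disc, so it is connected.

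For $c=0$ and fixed $U\ne0$, the inequality defining $B$ reads
$$m_2|w|-\sqrt{1+U^2+m_1m_2|w|^2}<|U|.$$
Its left side increases with $|w|$ and is negative at $|w|=0$. ∎

**3.** Along the orbit of planet $k$, the complex number $\zeta_k=G_k/r-1/G_k+iu_k$ is multiplied by $e^{i\theta}$ when the polar angle increases by $\theta$. Starting from a collision state, the inverse distance to the Sun is thus
$$s_k(\theta)=G_k^{-2}+(1/r-G_k^{-2})\cos\theta-(u_k/G_k)\sin\theta .$$
If $\Gamma D\ne0$, then $s_1-s_2$ has exactly two zeros, both simple. One is $\theta=0$, and the other is given by
$$\cot\frac\theta2=\frac{G_2^2-G_1^2}{\Gamma D}.\tag{5}$$
We call the two intersection points the *nodes*. By substitution, the radius $r'$ of the second node satisfies
$$\frac1{r'}-\frac1r=\frac{2\Gamma D\,(u_1G_1-u_2G_2-\Gamma D/r)}{(G_1^2-G_2^2)^2+\Gamma^2D^2}.\tag{6}$$

Placing both planets at the second node defines an analytic involution $\iota$ of $\mathscr S$. We write $N(b,\varphi)=(r',U')$ for the site of $\iota(b,\varphi)$, so that $N:\mathscr S\to B$ is a submersion. The functions $1/r'$ and $U'$ are rational in $(\cos\varphi,\sin\varphi)$, with coefficients analytic in $b$. These expressions are regular wherever $\Gamma D\ne0$, whatever the signs of the energies.

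**Lemma 2.2.** *For each $b\in B$, the function $\varphi\mapsto r'$ is constant on no interval.*

*Proof.* The trigonometric polynomial $\Gamma D$ has degree exactly $3$, while $u_1G_1-u_2G_2$ and $G_1^2-G_2^2$ have degree at most $2$. If (6) were constant, comparison of the harmonics of degree $6$ would give the value $-2/r$. This would mean $r'=-r$. ∎

**4.** For a state in $\mathscr S$, let $P_k$ be the period of planet $k$, and let $\tau_k\in(0,P_k)$ be the time it needs to reach the second node. Set
$$\nu=P_1/P_2,\qquad \sigma=(\tau_1-\tau_2)/P_2 .$$
These functions are analytic, and $\partial_\varphi\nu\ne0$ by (3). For an integer $n\geq0$, the planets collide at the second node at time $nP_1+\tau_1$ if and only if
$$n\nu+\sigma\in\mathbb Z.\tag{7}$$
A state is *free* if $\nu$ is irrational and (7) fails for all $n\ge0$.

**Lemma 2.3.** *Free states are residual in $\mathscr S$.*

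*Proof.* Since $\nu$ is a submersion, it suffices to show that, for fixed $n$, (7) cannot hold on an open set. If it did, $\iota$ would be induced there by the flow, with a variable time. Such a map preserves the restriction of the symplectic form to the energy level.

On the manifold of collision states, this form equals $dU\wedge dr$. We would get $dU'\wedge dr'=dU\wedge dr$. Contracting with $\partial_\varphi$ gives $\partial_\varphi r'=0$, which contradicts Lemma 2.2. ∎

## 3. Itineraries between collision sites

### 3.1 Node moves and radial moves

A *node move* goes from $b$ to $N(b,\varphi)$, where $(b,\varphi)\in\mathscr S$. We do not require (7) at this stage.

A *collision arc* is the motion from a collision state up to the first later time $T$ at which $x=0$. It is *nondegenerate* if, with the initial $Q$ and $U$ fixed, the map $(\varphi,t)\mapsto x$ has rank $2$ at $t=T$. When planet 2 falls into the Sun, we continue its motion by the usual regularization, that is, by a rebound along the same ray.

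Suppose $c=0$. From the state $(b,0)$, both planets move on one ray, with planet 1 on the outside. Let $\mathscr O$ be the set of $b\in B$ for which this motion gives a nondegenerate collision arc, along which planet 1 does not reach the Sun, and whose final site $h(b)=(\hat r,\hat U)$ belongs to $B$. The set $\mathscr O$ is open and $h$ is analytic. We call $b\mapsto h(b)$ a *radial move*. Let $\rho(r,U)=(r,-U)$.

**Lemma 3.1.** *The map $\rho\circ h$ is an involution of $\mathscr O$. For fixed $U\neq0$, the site $(r,U)$ belongs to $\mathscr O$ when $|w|$ is small enough. As $|w|\to0$,*
$$|\hat U|\to0\ \text{ if } m_1=m_2,\qquad |\hat U|\to\infty\ \text{ if } m_1<m_2 .$$

*Proof.*

• We first compute the nondegeneracy condition. Take the ray as the positive real axis, and let $\hat u_k$ be the final radial velocities. The quantity
$$\operatorname{Im}q_k/|q_k|+G_k\operatorname{Re}v_k$$
is a first integral of the Kepler problem. Differentiating at $\varphi=0$, where $G_k=0$, gives
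$$\partial_\varphi\operatorname{Im}x(T)=r\hat r|w|\,\Lambda,\qquad \Lambda=m_2(u_1-\hat u_1)+m_1(u_2-\hat u_2).$$
The derivative $\partial_tx=\hat u_1-\hat u_2$ is real. It is nonzero, since otherwise the two motions would coincide. So the arc is nondegenerate if and only if $\Lambda\ne0$.

Reversing time gives an arc from $(\rho h(b),0)$ to the site $\rho(b)$, with the same $\Lambda$. This proves the first claim.

• Fix $U\ne0$ and let $|w|\to0$. Both motions converge to one radial motion of energy $-\frac12$. The difference $|q_1|-|q_2|$ starts with positive derivative and is convex until planet 2 reaches the Sun. Hence the first arrival times at the Sun satisfy $t_2<t_1$, and $t_1-t_2\to0$.

The planets therefore first meet at a time in $(t_2,t_1)$, with $\hat r\to0$ and
$$\hat u_1=-\sqrt{2/\hat r+2e_1},\qquad \hat u_2=\sqrt{2/\hat r+2e_2}.$$
If $m_1<m_2$, both $\hat U=m_1\hat u_1+m_2\hat u_2$ and $\Lambda$ are equivalent to $(m_2-m_1)\sqrt{2/\hat r}$. If $m_1=m_2$, then
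$$\hat U=\frac{e_2-e_1}{\hat u_2-\hat u_1}=\frac{-U|w|}{\hat u_2-\hat u_1}$$
is nonzero and tends to $0$, while $\Lambda=U-\hat U\to U$. In both cases $\Lambda\ne0$. Finally $h(b)\in B$, because $\hat U\neq0$ and both energies are negative. ∎

### 3.2 Connectivity

An *itinerary* is a finite sequence of consecutive moves. Radial moves are used only when $c=0$.

**Proposition 3.2.** *For any two sites in $B$, there is an itinerary from the first to the second.*

*Proof.* Since $\iota$ is an involution, being joined by node moves is an equivalence relation. A given sequence of node moves, with its angles fixed, depends continuously on the initial site. Consequently, a class with nonempty interior is open.

• Suppose $c\neq0$, and use the coordinate $z$ of (4). We have $m_1\zeta_1+m_2\zeta_2=z-\eta$, where
$$\eta=\frac{m_1}{G_1}+\frac{m_2}{G_2}-\frac1c=\frac{m_1m_2g^2}{c\,\Gamma}.$$
A node move thus satisfies
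$$z'-\eta=e^{i\theta}(z-\eta),\qquad |z'|^2-|z|^2=2\eta c\Big(\frac1{r'}-\frac1r\Big).\tag{8}$$

Fix $b\in B$. The last expression is regular and vanishes at $\varphi=0$. By Lemma 2.2, it does not vanish identically. As it is rational in $(\cos\varphi,\sin\varphi)$, we can choose $\varphi$ such that
$$(b,\varphi)\in\mathscr S,\qquad\partial_\varphi|z'|^2\ne0 .$$

Let $J(\psi)$ be the Jacobian determinant of
$$(\varphi,\psi)\longmapsto z''=N\big(N(b,\varphi),\psi\big)$$
at this value of $\varphi$. It is rational in $(\cos\psi,\sin\psi)$. For the second move, at $\psi=0$, we have $\eta=\partial_\psi\eta=0$, and (5) gives $\theta=\pi$ and $\partial_\psi\theta\ne0$. By (8), at $\psi=0$,
$$\partial_\varphi z''=-\partial_\varphi z',\qquad \partial_\psi z''=-iz'\,\partial_\psi\theta .$$
These vectors are independent, so $J(0)\ne0$.

Hence $J$ has finitely many zeros, and $J(\psi)\ne0$ for some $\psi$ with $(N(b,\varphi),\psi)\in\mathscr S$. The class of $b$ has nonempty interior. All classes are therefore open, and Lemma 2.1 shows that there is only one.

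• Suppose $c=0$. The real part of $m_1\zeta_1+m_2\zeta_2$ is the same at both nodes, and its imaginary part is $U\ne0$. Since this number is rotated by $\theta\neq0$, every node move satisfies
$$U'=-U .$$
Thus node moves preserve each set $B\cap\{|U|=U_0\}$ and exchange its two intervals. By Lemma 2.2, each class has nonempty interior in this set, so it is relatively open. The classes are therefore exactly the sets $B\cap\{|U|=U_0\}$.

Consider two classes. By Lemma 3.1, the values of $|\hat U|$ obtained from each of them contain an interval $(0,\varepsilon)$ if $m_1=m_2$, and an interval $(1/\varepsilon,\infty)$ otherwise. We may thus choose $b\in\mathscr O$ in the first class and $\tilde b\in\mathscr O$ in the second, with the same $|\hat U|$. A radial move leads from $b$ to $h(b)$, node moves lead on to $\rho h(\tilde b)$, and a radial move leads to $\rho(\tilde b)$. This site lies in the second class. ∎

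## 4. Construction of collision chains

An *encounter* is a quadruple $\xi=(Q,U,\varphi^-,\varphi^+)$ such that $\xi^\pm=(Q,U,\varphi^\pm)$ are collision states and
$$\varphi^+-\varphi^-\notin\pi\mathbb Z.\tag{9}$$
A *chain* is a finite sequence of encounters $\xi_0,\dots,\xi_\ell$ such that, for $1\le j\le\ell$, a nondegenerate collision arc goes from $\xi_{j-1}^+$ to $\xi_j^-$. We denote its duration by $T_j$.

An *exit* is a collision state with $e_1>0$ whose motion lies in $\mathscr P$ for all $t>0$. An *entrance* is defined in the same way with $t<0$.

**Lemma 4.1.** *If $|c|<c_*$, there are nonempty open sets of exits and of entrances whose sites belong to $B$.*

*Proof.* Choose $r\in(0,2m_2)$ with $|c|<m_1\sqrt{2r}+m_2\sqrt{2r-r^2/m_2}$. Then choose $G_1,G_2$ such that
$$0<|G_1|<\sqrt{2r},\qquad 0<|G_2|<\sqrt{2r-r^2/m_2},\qquad m_1G_1+m_2G_2=c .$$
The conditions $e_1=0$ and $e_2=-1/(2m_2)$ determine nonzero radial velocities up to sign. We select the signs so that $D\ne0$. By (3), $e_1$ takes both signs at nearby angles. Thus the site is in $B$, and we obtain a state with $e_1>0$ and $\Gamma D\neq0$.

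Replacing $(u_1,u_2)$ by $(-u_1,-u_2)$ gives a second such state. In one of the two, planet 1 is leaving the interior of the ellipse of planet 2. The conics meet at only two points, both transversely, and planet 1 goes to infinity, so it cannot meet the ellipse again. This state is an exit, and the other one is an entrance. All the conditions used are open. ∎

**Proposition 4.2.** *Let $O^-,O^+$ be nonempty open sets of collision states, modulo rotations, with sites in $B$. Let $F\subset\mathscr X$ be finite, and let $\varepsilon>0$. There is a chain with $\xi_0^-\in O^-$ and $\xi_\ell^+\in O^+$ whose arcs, with their collision points removed, are $\varepsilon$-dense in $F$.*

*Proof.*

• Each point of $F$ determines a pair of ellipses. Either of its nodes gives a state in $\mathscr S$, hence a node move. By Proposition 3.2, there is an itinerary from a site of $O^-$ to a site of $O^+$ which contains all these moves. By inserting pairs of opposite node moves, we ensure that each radial move is immediately preceded by a node move.

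• We perturb the initial site, the angles of the node moves, and the two end angles $\varphi_0^-,\varphi_\ell^+$. Since $N$ is a submersion and $h$ is a local diffeomorphism, the initial state of each node move is a submersive function of these parameters. By Lemma 2.3, we may assume that all these states are free.

We may also assume (9) at every junction. Indeed, the outgoing angle is a free parameter except before a radial move. In that case the incoming state belongs to $\mathscr S$ and $c=0$, so $\sin\varphi^-\neq0$.

The forward motion of a free state is dense in the torus of all positions on its two ellipses. If the perturbation is small, there is therefore $T>0$ such that the motions of our free states during the time interval $(0,T]$ are $\varepsilon/2$-dense in $F$.

• It remains to replace the moves by arcs. Let $p\to\infty$ be an integer parameter. We construct by induction arcs whose initial and final states converge, modulo rotations, to those of the moves. Suppose the preceding arcs have led to a site $\tilde b$ converging to the initial site $b$ of the next move. If this move is radial, we use the radial move from $\tilde b\in\mathscr O$.

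Otherwise, let $(b,\varphi)$ be its free state. Since $\partial_\varphi\nu\neq0$, there is $\tilde\varphi=\varphi+O(1/p)$ such that $p\nu+\sigma$ is an integer at $(\tilde b,\tilde\varphi)$. The planets then collide at the second node. Their *first* collision also takes place there. Indeed, a return of both planets to the first node makes the motion periodic, and a collision at the second node must then occur within that period.

Let $nP_1+\tau_1$ be the time of the first collision. Since $(b,\varphi)$ is free, $n\to\infty$ as $p\to\infty$. Let $t_1,t_2$ be the corresponding arrival times of the planets at the second node, viewed as functions of the initial angle. At the collision,
$$t_1'-t_2'=P_2\,(n\,\partial_\varphi\nu+\partial_\varphi\sigma)\ne0$$
for large $p$. Differentiating $q_1(t_1)=q_2(t_2)$ gives $\partial_\varphi x=-t_1'v_1+t_2'v_2$, whence
$$\partial_\varphi x\wedge\partial_tx=(t_1'-t_2')\,v_1\wedge v_2\ne0 .$$
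The arc is nondegenerate. Its final state $\iota(\tilde b,\tilde\varphi)$ converges to $\iota(b,\varphi)$, which completes the induction.

For large $p$, condition (9) and the end conditions persist. The arcs replacing node moves last longer than $T$, so they are $\varepsilon$-dense in $F$. ∎

## 5. Escape orbits and proof of the theorems

### 5.1 Shadowing and escape

**1.** Let $\Phi_\mu^t$ be the flow of (1), with binary collisions regularized (see [LC20, SM71]). In terms of the Jacobi vector $R=q_1-\frac{\mu m_2}{1+\mu m_2}q_2$, the equations are
$$\ddot q_2=(1+\mu m_2)f(q_2)+\mu m_1\big(f(q_1)-f(x)\big),\qquad \ddot R=\frac{1+\mu}{1+\mu m_2}\big(f(q_1)+\mu m_2f(x)\big).\tag{10}$$
Near $q_2=0$, Levi-Civita's substitution $q_2=\lambda^2$, $dt=|\lambda|^2d\tau$ makes this system analytic, including at $\mu=0$. The Kepler energy $E$ of the pair becomes an additional variable, subject to $2|\lambda'|^2-E|\lambda|^2=1+\mu m_2$. We need two standard consequences.

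- **(R1)** Along a compact piece of motion with $q_1\ne0$, $x\neq0$ and both ends in $\mathscr P$, the final state depends analytically on the initial state, on the time and on $\mu\ge0$.
- **(R2)** For $\mu>0$, the points of $M_\mu$ whose orbit meets a binary collision form a set of measure zero.

To see that (R2) holds on each level, note that at $\lambda=0$ the constraint, the energy and the angular momentum have independent differentials in $(\lambda',E,\dot R)$. So $\{\lambda=0\}$ has codimension $2$ in the regularized level, and the union of its orbits has measure zero. The other pairs are treated in the same way.

**2.** We now describe the passage through one encounter.

**Lemma 5.1.** *Each encounter has a neighborhood $\mathscr N$ with the following property. There are $t_*>0$ and, for small $\mu>0$, continuous maps $Z_\mu:\mathscr N\to M_\mu$ such that, for each fixed $t\in(0,t_*]$,*
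$$\Phi_\mu^{\pm t}\big(Z_\mu(\xi)\big)=\Phi_0^{\pm t}(\xi^\pm)+O(\mu^{2/3})$$
*uniformly in $\xi\in\mathscr N$.*

*Proof.*

• The relative velocities $w^\pm$ of $\xi^\pm$ have equal norms and are not parallel. There is therefore a unique hyperbolic solution of $Y''=f(Y)$, with pericenter at time $0$, such that $Y'(\pm\infty)=w^\pm$. It depends smoothly on $\xi$. We define $Z_\mu(\xi)$ by
$$Q(0)=Q,\qquad V(0)=V+i\alpha Q,\qquad x(0)=\mu Y(0),\qquad w(0)=(1+\beta)Y'(0).$$
At this point, $H_\mu$ and $C_\mu$ are smooth functions of $(\xi,\alpha,\beta,\mu)$. When $\alpha=\beta=\mu=0$, they equal $-\frac12$ and $c$, and
$$\partial_\alpha C=|Q|^2,\qquad\partial_\beta C=0,\qquad\partial_\beta H=m_1m_2|Y'(0)|^2 .$$
The implicit function theorem gives $\alpha,\beta=O(\mu)$ such that $Z_\mu(\xi)\in M_\mu$.

• We treat positive times, the other case being identical. The curve $y(t)=\mu Y(t/\mu)$ solves $\ddot y=\mu f(y)$. For uniform constants $\kappa,L>0$,
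$$\kappa(\mu+t)\le|y(t)|\le L(\mu+t),\qquad |\dot y(t)-w^+|\le \frac{L\mu}{\mu+t}.$$
Let $A(t)=\max_{[0,t]}|\dot x-\dot y|$. Then $A(0)=O(\mu)$ and $|x-y|\le tA(t)$. As long as $A\le\kappa/2$ and $t\le t_*$, equation (1) yields
$$|\ddot x-\ddot y|=O\Big(\mu+t+\frac{\mu t}{(\mu+t)^3}A(t)\Big).$$
Since $\int_0^\infty\mu t(\mu+t)^{-3}dt=\frac12$, Gronwall's inequality gives $A(t)=O(\mu+t^2)$. For $t_*$ small, this estimate holds on all of $[0,t_*]$, and $|x(t)|\ge\kappa t/2$ there.

• At time $t_1=\mu^{1/3}$ we obtain
$$(x,\dot x)=(t_1w^+,w^+)+O(\mu^{2/3}),\qquad \dot Q(t_1)=V+t_1f(Q)+O(\mu^{2/3}),$$
and $Q(t_1)=Q+t_1V+O(\mu^{2/3})$. The Kepler motion starting from $\xi^+$ satisfies the same estimates. On $[t_1,t_*]$, the terms of (1) containing $\mu$ are $O(\mu/t^2)$, so their integral is $O(\mu^{2/3})$. A second application of Gronwall's inequality finishes the proof. ∎

**Proposition 5.2 (Shadowing).** *Let $\xi_0,\dots,\xi_\ell$ be a chain, and let $\varepsilon>0$. If $\mu>0$ is small enough and $a$ is close enough to $(Q_0,U_0,\varphi_0^-)$, there are encounters $\tilde\xi_j$ and times $\tilde T_j$, within $\varepsilon$ of $\xi_j$ and $T_j$, such that $\tilde\xi_0^-=a$ and*
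$$\Phi_\mu^{\tilde T_j}\big(Z_\mu(\tilde\xi_{j-1})\big)=Z_\mu(\tilde\xi_j),\qquad 1\le j\le\ell .$$

*Proof.* Take $t_*$ small. Near $\Phi_0^{-t_*}(\xi_j^-)$, complete $(H_0,C_0)$ to a chart by a map $\chi_j$ with values in $\mathbb R^6$. For small $\mu$, the map $(H_\mu,C_\mu,\chi_j)$ is injective on a fixed neighborhood of this point. It is therefore enough to solve
$$\chi_j\Big(\Phi_\mu^{\tilde T_j-t_*}Z_\mu(\tilde\xi_{j-1})\Big)-\chi_j\Big(\Phi_\mu^{-t_*}Z_\mu(\tilde\xi_j)\Big)=0,\qquad 1\le j\le\ell .\tag{11}$$
We fix $\tilde\xi_0^-=a$ and $\tilde\varphi_\ell^+=\varphi_\ell^+$. The $6\ell$ remaining unknowns form the blocks
$$(\tilde\varphi_{j-1}^+,\tilde T_j,\tilde Q_j,\tilde U_j,\tilde\varphi_j^-),\qquad 1\le j\le\ell .$$

By Lemma 5.1 and (R1), the left side of (11) is continuous and converges uniformly, as $\mu\to0$, to
$$\chi_j\big(\Phi_0^{\tilde T_j-t_*}\tilde\xi_{j-1}^+\big)-\chi_j\big(\Phi_0^{-t_*}\tilde\xi_j^-\big).$$
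The given chain is a zero of this limit system, whose Jacobian matrix is block triangular.

Consider a vector in the kernel of the $j$-th diagonal block. Applying $\Phi_0^{t_*}$, we see that its components along $(\tilde\varphi_{j-1}^+,\tilde T_j)$ move the end of the arc tangentially to $\{x=0\}$. These components vanish, since the arc is nondegenerate. The other four then vanish too, since they are coordinates on the manifold of collision states.

The zero thus has local Brouwer degree $\pm1$. It persists under uniformly small continuous perturbations, which proves the claim. ∎

By Lemma 5.1 and (R1), as $\varepsilon$ and $\mu$ tend to zero, the resulting orbit approaches every point of the arcs which lies in $\mathscr P$.

**3.** The last ingredient is a classical escape criterion.

**Lemma 5.3.** *Let $y\in M_0$ have $e_1>0$ or $e_2>0$, and suppose its motion stays in $\mathscr P$ for $t\geq0$. There is a neighborhood $\mathscr V$ of $y$ such that, for small $\mu$, the corresponding planet goes to infinity along all regularized solutions starting in $\mathscr V\cap M_\mu$, uniformly as $t\to+\infty$.*

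*Proof.* We assume $e_1>0$, the other case being analogous. On $M_\mu$,
$$\frac{m_1}{|q_1|}+\frac{m_2}{|q_2|}+\frac{\mu m_1m_2}{|x|}\ge\frac12 .$$
Together with (10), this gives $R_0$ such that, for small $\mu$, the inequalities $|q_2|\le4$ and $|R|\ge R_0$ imply $|q_2|\le3$ and $|\ddot R|\le2/|R|^2$. In this region, $(\frac{d}{dt}|R|)^2-4/|R|$ is nondecreasing as long as $|R|$ increases. Hence the conditions
$$|q_2|<4,\qquad |R|>R_0,\qquad \tfrac{d}{dt}|R|>2|R|^{-1/2}$$
persist and force $|R|$ to grow at least linearly, with locally uniform speed. The Kepler motion of $y$ satisfies them at some finite time. By continuity, so do the nearby solutions for small $\mu$. ∎

The lemma also holds with time reversed. Uniform escape implies that the points concerned are wandering. By (R2), almost all of them belong to $\mathscr E_\mu$.

### 5.2 Asymptotic density: proof of Theorems 1.2 and 1.1

*Proof of Theorem 1.2.*

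• Choose a finite set $F\subset\mathscr X$ which is $\delta/4$-dense in $K$. Proposition 4.2 provides a chain whose arcs are $\delta/4$-dense in $F$. If $|c|<c_*$, we use Lemma 4.1 to make $\xi_0^-$ an entrance and $\xi_\ell^+$ an exit.

• By Proposition 5.2, for all small $\mu$ there is a regularized solution in $M_\mu$ on which finitely many points of $\mathscr P$ form a $3\delta/4$-dense set in $K$. If $|c|<c_*$, Lemma 5.3 shows that it escapes in both directions of time.

• The $\delta$-density and the escape persist under small changes of the initial point in $M_\mu$. By (R2), we may choose this point so that no binary collision occurs. Triple collision is excluded by the escape when $|c|<c_*$, and by Sundman's theorem [SM71] when $c\ne0$. ∎

*Proof of Theorem 1.1.*

• By compactness, $M_\mu\cap K$ lies within $\delta/3$ of $M_0\cap K$ for small $\mu$.

• Consider the points of $M_0$ such that
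$$G_1\ne0,\qquad e_1e_2\neq0,\qquad e_1\ne e_2,$$
and whose motion never meets $\{x=0\}$. They are dense, by paragraph 1 of Section 2 and because $\{x=0\}$ has codimension $2$. Choose a finite set of such points which is $\delta/3$-dense in $M_0\cap K$.

• Let $y$ be one of them. If one of its energies is positive, Lemma 5.3 shows that $y$ is within $\delta/3$ of $\mathscr E_\mu$ for small $\mu$.

• Otherwise, its orbits are two distinct ellipses. Since $m_1=m_2$ and $c=0$, we have $G_1=-G_2$. The inverse radii $s_1(\theta)$ and $s_2(\theta)$ then have the same constant term $G_1^{-2}$. Their difference is a nonzero combination of $\cos\theta$ and $\sin\theta$, so it has two simple zeros. Thus $y\in\mathscr X$, and Theorem 1.2 gives the same conclusion. ∎

### 5.3 The rate: proof of Theorem 1.3

• Let $O\subset\mathscr S$ be the set of initial states $\xi_0^-$ of chains ending with an exit from the open set of Lemma 4.1. It is dense by Proposition 4.2. It is open by the nondegeneracy of the arcs. We define $\mathscr X'$ as the set of points of $\mathscr X\cap\mathscr P$ whose two nodes both give states in $O$. Since $O\cap\iota(O)$ is open and dense in $\mathscr S$, the set $\mathscr X'$ is open and dense in $\mathscr X$.

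By compactness, it suffices to consider $y$ in a small neighborhood of one point of $\mathscr X'$. All constants below are uniform in this neighborhood. Fix $\gamma'$ with $\max(\gamma,0)<\gamma'<1/3$, and a prime $n\in[\mu^{-\gamma'},2\mu^{-\gamma'}]$.

• Move $y$ by $O(1/n)$ so that $\nu=p/n$, with $p$ prime to $n$. On the torus of positions on the two ellipses, use phases $l_k\in\mathbb R/\mathbb Z$ with $\dot l_k=1/P_k$. The orbits are the level sets of $nl_2-pl_1$. The torus contains two collision states $a,a'$. Since the ellipses cross transversely, $|x|$ is comparable to the distance to $\{a,a'\}$.

Changing $l_2$ by at most $1/(2n)$, we place $y$ on the orbit of $a$. This orbit also contains a point $a''=a'-(0,\epsilon)$ with $|\epsilon|\le1/(2n)$. We may assume that the motion of $y$ reaches $a$ before $a''$. Otherwise, we translate $y$ by $(0,\epsilon)$ and exchange the roles of $a$ and $a'$.

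Parametrize this Kepler motion by $t\in[-T,0]$, with $T=O(n)$, and denote its relative position by $x^0(t)$. It starts at a distance from $\{a,a'\}$ which is bounded below. Apart from the final approach, its passages near $a$ and $a'$ have offsets $j/n$ and $j/n-\epsilon$ in $l_2$. Here $j$ is a nonzero integer, and each offset occurs at most once. Therefore, for $t_*$ small and fixed,
$$\min_{[-T,-t_*]}|x^0|\ge\frac{\kappa}{n},\qquad \int_{-T}^{-t_*}\frac{dt}{|x^0|^2}=O\Big(\sum_{j=1}^n\frac nj\Big)=O(n\log n),\tag{12}$$
for some $\kappa>0$.

• By Proposition 5.2 and Lemma 5.3, there is an encounter $\xi$ with $\xi^-=a$ such that a neighborhood of $Z_\mu(\xi)$ in $M_\mu$ escapes uniformly. We follow the solution through $Z_\mu(\xi)$ backwards. At time $-t_*$, it is $O(\mu^{2/3})$-close to the Kepler motion above, by Lemma 5.1.

Use the Poincaré variables of the two planets, which are regular near nondegenerate ellipses. The perturbing accelerations are $O(\mu/|x|^2)$. As long as $|x-x^0|\le\kappa/(2n)$, estimate (12) shows that the osculating ellipses differ from the unperturbed ones by $O(\Delta)$, where
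$$\Delta=\mu^{2/3}+\mu n\log n .$$
The phases then differ by $O(n\Delta)$. Since $\gamma'<1/3$, we have $n\Delta=o(1/n)$. The estimates thus remain valid on the whole interval $[-T,-t_*]$.

At time $-T$, the solution is within $O(1/n)=o(\mu^\gamma)$ of the original point $y$. By (R2), there are points of $\mathscr E_\mu$ arbitrarily close to it. This proves Theorem 1.3. ∎
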